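\documentclass[12pt]{amsart}

\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Plastikstufes in tight contact manifolds]{Plastikstufes in tight contact manifolds from a subloose Legendrian unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every overtwisted contact manifold contains a plastikstufe, i.e.~a family of two-dimensional overtwisted discs parametrised by a closed manifold, called its core. Conversely, a plastikstufe with toric core is known to force overtwistedness, which covers dimensions three and five. We show that the converse fails in every odd dimension at least seven: there are closed contact manifolds which are tight, and even weakly fillable, but which contain a plastikstufe with core $S^2\times\T^k$. The starting point is a weakly fillable five-manifold in which an ambient surgery on the standard Legendrian unknot produces a link with a loose component. We also prove a general criterion: if the symplectisation of $Y$ contains an exact Lagrangian cylinder with two positive ends, one of them loose in the complement of the other, then $Y\times\C$ contains a plastikstufe.
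\end{abstract}

\maketitle

\section{Introduction}

The plastikstufe was introduced by Niederkr\"uger \cite{Ni} as a high-dimensional counterpart of the overtwisted disc. In a contact manifold of dimension $2n+1$ it is a product of the overtwisted disc with a closed $(n-1)$-manifold, called the core; see Definition \ref{defn:ps}. Like the overtwisted disc, it obstructs (semipositive) strong symplectic fillings. Borman--Eliashberg--Murphy \cite{BEM} later defined overtwisted contact structures in all dimensions, classified them by an h-principle, and showed that they contain plastikstufes. A contact structure which is not overtwisted is called tight. This leaves the basic problem of whether the two generalisations agree.

\begin{question}
\label{q:main}
Is every contact manifold which contains a plastikstufe overtwisted?
\end{question}

The answer is known to be positive under additional assumptions.

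\begin{thm}[\cite{CMP,CN}]
\label{thm:known}
A contact manifold is overtwisted if it contains a plastikstufe which either
\begin{enumerate}
\item lies in an embedded ball, has spherical core, and has trivial rotation in the sense of \cite{MNPS}; or
\item has a torus as its core.
\end{enumerate}
\end{thm}

Part (1) is due to Casals--Murphy--Presas, building on work of Murphy--Niederkr\"uger--Plamenevskaya--Stipsicz \cite{MNPS}. Part (2) is proved by Chiang and Niederkr\"uger-Eid; toric cores were also studied by Adachi \cite{Ad}. Part (2) answers Question \ref{q:main} in dimension five, where the core is a circle. Our main result is that the answer is negative in all remaining dimensions.

\begin{thm}
\label{thm:main}
For every $n\ge3$ there exists a closed contact manifold of dimension $2n+1$ which
\begin{itemize}
\item contains a plastikstufe with core $S^2\times\T^{n-3}$;
\item admits a semipositive weak symplectic filling; and
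\item is tight.
\end{itemize}
\end{thm}

In particular, the model plastikstufe with core $S^2$ has a tight neighbourhood. Thin neighbourhoods of overtwisted contact submanifolds with trivial normal bundle were shown to be tight by Hern\'andez-Corbato--Mart\'in-Merch\'an--Presas \cite{HMP}, but that result does not concern families of overtwisted discs over a closed manifold. Theorem \ref{thm:main} also shows that the exactness assumption in the obstruction to weak fillings of Massot--Niederkr\"uger--Wendl (Theorem \ref{thm:mnw} below) cannot be removed, not even for plastikstufes.

\begin{rem}
The preprint \cite{Hu} by Huang asserts that any embedded plastikstufe implies overtwistedness, in any dimension. Theorem \ref{thm:main} contradicts this assertion in dimension at least seven. We have not tried to locate the step in \cite{Hu} which fails for our examples. There is no conflict with Theorem \ref{thm:known}, since our cores are not tori and are not contained in balls.
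\end{rem}

The mechanism comes from the work \cite{DRG} of Dimitroglou Rizell--Golovko. They call a Legendrian \emph{subloose} if it has an exact Lagrangian cobordism to a loose one, and they show that the Legendrian lift of the Bohr--Sommerfeld cover of the Clifford torus is subloose but not loose. That torus is rigid only with twisted coefficients, and it turns loose when the cone point of its front is resolved by an ambient surgery. We make the \emph{standard unknot} of a closed contact five-manifold behave in the same way. The role of the twisted coefficients is taken over by the cohomology class of a weak filling.

\begin{thm}[Propositions \ref{prop:filling} and \ref{prop:cylinder}]
\label{thm:five}
There is a closed contact five-manifold $Y$, weakly filled by a symplectic manifold with vanishing first Chern class, whose symplectisation contains an exact Lagrangian filling $S^2\times[0,1]$ of a Legendrian link $A\sqcup B$, where $A$ is loose in $Y\setminus B$.
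\end{thm}

The manifold $Y$ is the open book with page $T^*S^2$ whose monodromy is the square of the left-handed Dehn twist, although we do not use this description. Such open books were studied by Chiang--Ding--van Koert \cite{CDK}. The weak filling comes from Seidel's observation \cite{Se} that the squared Dehn twist becomes trivial after a non-exact deformation of the symplectic form. The same observation underlies the subflexible Weinstein domains of Murphy--Siegel \cite{MS}.

We then pass from Lagrangian cylinders to plastikstufes. On $\C$ we use the coordinates $(u,\varphi)$ of the point $\sqrt u\,e^{i\varphi}$.

\begin{thm}
\label{thm:criterion}
Let $(M,\ker\alpha)$ be a closed contact manifold of dimension at least five, and let $S$ be a closed connected manifold. Suppose that a Legendrian link $A\sqcup B\subset M$ has an exact Lagrangian filling $S\times[0,1]$ inside the symplectisation, and that the component $A$ is loose in $M\setminus B$. Then $(M\times\C,\ker(\alpha+u\,d\varphi))$ contains a plastikstufe with core $S$.
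\end{thm}

This is proved in Section \ref{sec:ps}. In Section \ref{sec:closed} we deduce Theorem \ref{thm:main} by embedding large parts of $Y\times\C$ into closed weakly fillable manifolds.

\section{Background}

All contact structures are cooriented. The canonical one-form of a cotangent bundle is denoted by $\lambda=p\,dq$.

\subsection{Plastikstufes and weak fillings}

Let $(\rho,\varphi,z)$ be cylindrical coordinates on $\R^3$. The standard overtwisted disc is $D_{\mathrm{ot}}=\{z=0,\ \rho\le\pi\}$, for the contact form
$$\alpha_{\mathrm{ot}}=\cos\rho\,dz+\rho\sin\rho\,d\varphi.$$

\begin{defn}
\label{defn:ps}
Let $S$ be a closed connected manifold. A contact manifold of dimension $2\dim S+3$ \emph{contains a plastikstufe with core $S$} if it admits a contact embedding of a neighbourhood of
$$D_{\mathrm{ot}}\times 0_S\subset(\R^3\times T^*S,\ker(\alpha_{\mathrm{ot}}+\lambda)).$$
\end{defn}

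Following \cite{MNW}, a compact symplectic manifold $(X,\omega)$ with oriented boundary $(M^{2n+1},\ker\alpha)$ is a \emph{weak filling} if
$$\alpha\wedge(\omega|_{TM}+t\,d\alpha)^n>0\quad\text{for all }t\ge0.$$
A symplectic manifold whose first Chern class vanishes on $\pi_2$ is semipositive.

\begin{thm}[{\cite[Section 4]{MNW}}]
\label{thm:mnw}
If a closed contact manifold contains a plastikstufe, then it has no semipositive weak filling whose symplectic form is exact on that plastikstufe.
\end{thm}

An overtwisted contact manifold contains a plastikstufe inside a ball \cite{BEM}, \cite[Theorem 1.1]{CMP}, and every closed two-form is exact there. Hence a closed contact manifold with a semipositive weak filling is tight.

\subsection{Loose Legendrians}

We need two facts about the loose Legendrians of Murphy \cite{Mu}. Recall that inserting a sufficiently small loop into the Lagrangian projection of a Legendrian arc in $\R^3$ is a stabilisation. By definition, a loose chart is the product of a stabilised arc with a Lagrangian disc having a sufficiently large neighbourhood. Since the fibres of $T^*S^1$ are unbounded, we obtain the following criterion, which is also used in \cite[Section 3.5]{DRG}.

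\begin{lem}
\label{lem:loose}
Let $\gamma$ be a stabilised Legendrian arc in a box $O\subset\R^3$. If a connected Legendrian surface meets an embedded copy of $O\times T^*S^1$ precisely in $\gamma\times0_{S^1}$, then it is loose.
\end{lem}

\begin{thm}[{\cite{Mu}, \cite[Section 7.7]{CE}}]
\label{thm:murphy}
In a contact manifold of dimension at least five, every formal Legendrian embedding of a closed connected manifold is formally isotopic to a loose Legendrian embedding. Two loose embeddings which are formally isotopic are Legendrian isotopic.
\end{thm}

\subsection{Lagrangian fillings and ambient surgery}

The symplectisation of $(M,\ker\alpha)$ is $((0,\infty)\times M,d(s\alpha))$. By an \emph{exact Lagrangian filling} of a closed Legendrian $\Lambda$ we mean a properly embedded submanifold $L$ of half the dimension on which $s\alpha$ is exact, which is empty for $s$ small, and which equals $(0,\infty)\times\Lambda$ for $s$ large. When naming its diffeomorphism type we cut off the cylindrical end. Contactomorphisms lift to the symplectisation, so a filling of $\Lambda$ gives a diffeomorphic filling of any Legendrian isotopic to $\Lambda$.

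We use the following explicit form of the elementary cobordisms from \cite{DR}. For a function $f$ on $\R^2$ with regular value $0$, consider the Legendrian surface
$$\Lambda(f)=\left\{(x,y,z)=\left(\eta\nabla f(y),\,y,\,\tfrac23\eta^3\right);\ \eta^2=f(y)\right\}\subset(\R^2\times\R^2\times\R,\,dz-x\cdot dy).$$
Its front consists of the two sheets $z=\pm\frac23f^{3/2}$.

\begin{lem}
\label{lem:cob}
Let $f_s$, $s>0$, be a smooth family of functions on $\R^2$ such that $\partial_sf_s\ge0$ and such that $0$ is a regular value of $(s,y)\mapsto f_s(y)$. Then
$$x=\eta\nabla f_s(y),\qquad z=\tfrac23\eta^3+s\eta\,\partial_sf_s(y)$$
define a proper exact Lagrangian embedding of $\{(s,y,\eta);\ \eta^2=f_s(y)\}$ into the symplectisation. It is the cylinder over $\Lambda(f_s)$ wherever $f_s$ is independent of $s$.
\end{lem}

\begin{proof}
On the domain we have $d(\frac23s\eta^3)=z\,ds+s\,x\cdot dy$, and hence
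$$s(dz-x\cdot dy)=d\left(sz-\tfrac23s\eta^3\right).$$
The map is injective because $z$ is strictly increasing in $\eta$ for fixed $(s,y)$. The projection to $(s,y)$ is proper, and its differential has a kernel only at $\eta=0$, spanned by $\partial_\eta$. There $\partial_\eta(x,z)=(\nabla f_s,s\,\partial_sf_s)\ne0$.
\end{proof}

\section{A weakly fillable contact five-manifold}
\label{sec:Y}

\subsection{The construction}

Write $T^*S^2=\{(q,p)\in\R^3\times\R^3;\ |q|=1,\ q\cdot p=0\}$, put $a=|p|$, and let $S^*S^2=\{a=1\}$. On $\{a>0\}$ the function $a$ generates the $2\pi$-periodic normalised geodesic flow
$$\sigma_t(q,p)=\left(\cos t\,q+\sin t\,p/a,\ \cos t\,p-a\sin t\,q\right).$$
When $t$ is treated as a variable, $\sigma_t$ pulls $\lambda$ back to $\lambda+a\,dt$. Consider the contact manifolds
$$Y_1=(T^*S^2\times\R/2\pi\Z,\ \lambda+d\theta),\qquad Y_2=(S^*S^2\times\C,\ \lambda+\mu\,d\theta),$$
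where a point of this copy of $\C$ is written as $\sqrt\mu\,e^{i\theta}$. We define $Y$ by identifying $\{\mu>1\}\subset Y_2$ with $\{a>0\}\subset Y_1$ through
\begin{equation}
\label{eq:glue}
(v,\mu,\theta)\longmapsto\left(\frac{1}{\mu-1}\,\sigma_\theta(v),\ \theta\right),
\end{equation}
where the scalar acts on the covector. This map pulls $\lambda+d\theta$ back to $(\lambda+\mu\,d\theta)/(\mu-1)$. Thus $Y$ is a closed contact manifold, namely the union of $\{a\le1\}\subset Y_1$ and $\{\mu\le2\}\subset Y_2$ along their boundaries.

\subsection{The weak filling}

\begin{prop}
\label{prop:filling}
The contact manifold $Y$ has a weak filling with vanishing first Chern class.
\end{prop}

\begin{proof}
Let $\omega_\epsilon$ be the symplectic form on $T^*S^2$ obtained by adding $\epsilon$ times the area form of the base to $d\lambda$. For a suitable orientation of $S^2$, the action of $SO(3)$ has moment map $q\times p+\epsilon q$. The norm of this moment map is
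$$m_\epsilon=\sqrt{a^2+\epsilon^2}.$$
Its Hamiltonian flow rotates $(q,p)$ about the axis $q\times p+\epsilon q$ with unit speed, and so defines a circle action $\sigma^\epsilon$; cf.~\cite{Se}. For $\epsilon>0$ this action is defined on all of $T^*S^2$. On $\{a>0\}$ it is smooth in $\epsilon\ge0$, and $\sigma^0=\sigma$.

On $(T^*S^2\times T^*S^1,\ \omega_\epsilon+db\wedge d\theta)$ the function $m_\epsilon+b$ generates a free circle action which preserves $a$ and $b$. For small $\epsilon>0$ let $X_\epsilon$ be the symplectic cut \cite{Le} obtained from
$$\{a^2+b^2\le1,\ m_\epsilon+b\ge0\}$$
by collapsing the orbits in $\{m_\epsilon+b=0\}$. It is a compact symplectic manifold with smooth boundary $\{a^2+b^2=1\}$. The map
$$(v,\theta,b)\mapsto\left(\sigma^\epsilon_{-\theta}(v),\ \sqrt{m_\epsilon+b}\;e^{i\theta}\right)$$
identifies it with a domain in $(T^*S^2,\omega_\epsilon)\times\C$. Hence $c_1(X_\epsilon)=0$.

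The collapsed orbits near the boundary lie in $\{a>1/2\}$. A collar of $\partial X_\epsilon$ is therefore defined for $\epsilon=0$ as well, and it depends smoothly on $\epsilon\ge0$ together with its symplectic form. For $\epsilon=0$ this form has the primitive $\lambda+b\,d\theta$, whose Liouville vector field points outwards. Denote the induced contact form on $\partial X_0$ by $\alpha$. The maps
\begin{align*}
\{b>0\}&\to Y_1,& (q,p,\theta,b)&\mapsto(q,p/b,\theta),\\
\{a>0\}&\to Y_2,& (q,p,\theta,b)&\mapsto(\sigma_{-\theta}(q,p/a),\ \mu=1+b/a,\ \theta)
\end{align*}
are compatible with \eqref{eq:glue}, and they pull the two contact forms back to $\alpha/b$ and $\alpha/a$. Hence $(\partial X_0,\ker\alpha)=Y$.

Now trivialise the family of closed manifolds $\partial X_\epsilon$. The symplectic forms restrict to two-forms $\Omega_\epsilon$ on $Y$ which converge to $d\alpha$ as $\epsilon\to0$. The forms $(\Omega_\epsilon+t\,d\alpha)/(1+t)$ then converge to $d\alpha$ uniformly in $t\ge0$. Thus $X_\epsilon$ is a weak filling for all small $\epsilon>0$.
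\end{proof}

\subsection{Legendrian spheres of revolution}
\label{sec:revolution}

As in \cite{DRG}, we describe Legendrian surfaces with a circle symmetry by curves. We work in $J^1S^2=(T^*S^2\times\R,\lambda+dw)$. For $\kappa>0$ the map
$$j_\kappa(q,p,w)=(q,\kappa p,\kappa w)$$
is a contact embedding of the slab $\{|w|<\pi/\kappa\}$ into $Y_1\subset Y$. All our constructions in $J^1S^2$ involve a bounded range of $w$. We transfer them to $Y$ by $j_\kappa$, where $\kappa$ is chosen sufficiently small at the end.

Let $N\in S^2$ be the north pole. For $r\in\R$ and $a>0$ consider the circle
$$C(r,a)=\{\sigma_r(N,p);\ |p|=a\}\subset T^*S^2.$$
Different pairs $(r\bmod2\pi,\,a)$ give disjoint circles, and $\lambda$ pulls back to $a\,dr$ on the family of all of them. Consequently, a curve $(r,a,w)$ with $a>0$ and
\begin{equation}
\label{eq:profile}
dw+a\,dr=0
\end{equation}
sweeps out a Legendrian surface $\bigcup C(r,a)\times\{w\}$. We call such a curve a \emph{profile}.

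\begin{defn}
A profile is \emph{simple} if it runs from a point $(0,0,w_0)$ to a point $(r_1,0,w_1)$ with $r_1\in2\pi\Z$, if $r$ and $w$ are constant near both ends, and if its projection to the $(w,a)$-plane is embedded. We put
$$\Delta=\begin{cases}r_1,&w_1>w_0,\\ r_1+2\pi,&w_1<w_0.\end{cases}$$
\end{defn}

A simple profile determines an embedded Legendrian sphere, the two ends giving discs in the cotangent fibre over $N$.

\begin{lem}
\label{lem:simple}
Two simple profiles with the same value of $\Delta$ determine spheres which are Legendrian isotopic in $Y$.
\end{lem}

\begin{proof}
Let $\gamma\subset\C$ be a properly embedded oriented line which is radial outside a compact set. Choose the angles $\theta_0,\theta_1$ of its initial and final rays so that $0<\theta_1-\theta_0<2\pi$. Define a function $r'$ on $\gamma$ by $dr'=-\mu\,d\theta$, with $r'=-\theta_0$ on the initial ray. The circles $C(r',1)$ over the points of $\gamma$ form an embedded Legendrian cylinder in $Y_2$. By \eqref{eq:glue}, its part in $Y_1$ consists of the circles $C(r,a)$ with $r=r'+\theta$ and $a=1/(\mu-1)$. Thus $r=0$ on the initial ray, while on the final ray $r$ equals
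$$\Delta(\gamma)=\theta_1-\theta_0-\int_\gamma\mu\,d\theta.$$
If $\Delta(\gamma)\in2\pi\Z$, the cylinder closes up to an embedded Legendrian sphere in $Y$.

The sphere of a simple profile is of this form, with $\theta=\kappa w$ and $\mu=1+1/(\kappa a)$. By \eqref{eq:profile} we have $\int_\gamma\mu\,d\theta=\kappa(w_1-w_0)-r_1$. Moreover, $\theta_1-\theta_0$ equals $\kappa(w_1-w_0)$ if $w_1>w_0$, and it equals $\kappa(w_1-w_0)+2\pi$ otherwise. Hence $\Delta(\gamma)=\Delta$.

It remains to join two lines $\gamma_0,\gamma_1$ with $\Delta(\gamma_0)=\Delta(\gamma_1)$ through lines with that same value. Any two oriented properly embedded arcs in a disc are isotopic. So there is a smooth family $\gamma_t$ of embedded lines, all radial outside one compact set. Replace the initial ray of $\gamma_t$ by
$$\theta=\theta_0(t)+c(t)\chi(\mu),\qquad c(t)=\Delta(\gamma_0)-\Delta(\gamma_t),$$
where $\chi$ has compact support in the radial region and $\int\chi\,d\mu=1$. This adds $c(t)$ to $\Delta(\gamma_t)$, and it changes neither $\gamma_0$ nor $\gamma_1$. Since $\mu$ is unbounded we can take $\sup|\chi|$ arbitrarily small, so the modified lines remain embedded.
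\end{proof}

\section{Ambient surgery on the unknot}
\label{sec:surgery}

In this section we prove the second half of Theorem \ref{thm:five}.

\begin{prop}
\label{prop:cylinder}
There is a Legendrian link $A\sqcup B\subset Y$ with an exact Lagrangian filling $S^2\times[0,1]$ inside the symplectisation, such that $A$ is loose in $Y\setminus B$.
\end{prop}

Near either pole of $S^2$ we use geodesic normal coordinates $x\in\R^2$, the dual fibre coordinates $y$, and $z=w+x\cdot y$. The contact form becomes $dz-x\cdot dy$. The circle $C(r,a)$ is $\{x=\tilde r e,\ y=ae;\ |e|=1\}$, where $\tilde r=r$ at the north pole and $\tilde r=r-\pi$ at the south pole. For a radial function $f=f(a)$, $a=|y|$, the Legendrian $\Lambda(f)$ therefore has the profile
\begin{equation}
\label{eq:radial}
\tilde r=\eta f'(a),\qquad w=\eta\left(\tfrac23f(a)-af'(a)\right),\qquad\eta=\pm\sqrt{f(a)}.
\end{equation}

\subsection{Two representatives of the unknot}

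Let $f$ be a radial function which is a positive constant near $0$, which has $f'<0$ wherever $f\ne f(0)$, and which has $f(1)=0$. After scaling $f$ down we may assume that $\sqrt{f(0)}\,|f'|<1$ on $[0,1]$. Then $U=\Lambda(f)$ is a standard unknot in the chart at the north pole.

Apply Lemma \ref{lem:cob} to $f_s=f-c(s)$, where $c$ equals $2f(0)$ for small $s$, equals $0$ for large $s$, and has $c'<0$ in between. The result is a filling of $U$. It is a three-ball, since $(y,\eta)$ identifies its non-cylindrical part with $\{\eta^2<f(y)\}$.

By \eqref{eq:radial}, $w$ has the sign of $\eta$ along $U$. So the profile of $U$ is simple, with $r_1=0$. Orienting it from the upper end to the lower end, we get $\Delta=2\pi$.

For the second representative, start with the polygonal solution of \eqref{eq:profile} which has the following successive vertices:
$$
\begin{array}{c|cccccccc}
r&0&0&3&3&1&1&2\pi&2\pi\\
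a&0&2&2&10&10&1&1&0\\
w&0&0&-6&-6&14&14&15-2\pi&15-2\pi
\end{array}
$$
Its projection to the $(w,a)$-plane is embedded. Its projection to the $(r,a)$-plane has the single double point $(1,2)$, which cuts off a loop around the rectangle $[1,3]\times[2,10]$. The edge at height $a=1$ crosses $r=\pi$, where the front has a cone point over the south pole.

We modify the curve in the $(r,a)$-plane in two ways, and recompute $w$ from \eqref{eq:profile}. First, we round the corners on a very small scale. Second, we put the cone point into a standard form. Choose smooth radial functions $f_-\le f_+$ such that
\begin{itemize}
\item $f_-(a)=\delta(a^2-1/100)$ with $\delta>0$, and $f_+>0$ everywhere;
\item $f_+-f_-$ is constant near $0$ and vanishes for $a\ge2/5$; and
\item $f_+'>0$ for $a>0$.
\end{itemize}
After scaling both functions down we may assume that $\sqrt{f_+}\,f_\pm'<1/20$ for $a\le1/2$. In the chart at the south pole, the profile of $\Lambda(f_-)$ is the graph of a positive function $a(r)$ with its minimum at $r=\pi$. Over $|r-\pi|<1/10$ we replace the edge $a=1$ by a smooth graph with $0<a(r)\le1$ whose part in $\{a\le1/2\}$ agrees with this one.

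The projection to the $(w,a)$-plane is still embedded, because $w$ is monotone along the modified edge and stays larger than $8$ there. We have thus obtained a simple profile with $r_1=2\pi$ and $w_1>w_0$, so again $\Delta=2\pi$. Denote its Legendrian sphere by $T$. By Lemma \ref{lem:simple} it is Legendrian isotopic to $U$ in $Y$. In particular, $T$ is filled by a Lagrangian three-ball in the symplectisation of $Y$.

\subsection{Resolving the cone point}

We now perform on $T$ the surgery which is applied to the lift of the Clifford torus in \cite[Section 7]{DRG}. Since $\pi-3>1/10$, the sphere $T$ meets the region
$$\{|x|<1/10,\ |y|<1/2\}$$
of the chart at the south pole precisely in a translate of $\Lambda(f_-)$ in the $z$-direction. Apply Lemma \ref{lem:cob} to
$$f_s=f_-+\chi(s)(f_+-f_-),$$
where $\chi$ increases from $0$ to $1$, with $\chi'>0$ wherever $0<\chi<1$. The only critical point of $f_s$ is $y=0$, and $\partial_sf_s(0)>0$ when $f_s(0)=0$, so the hypotheses hold. The resulting Lagrangian stays over the above region and is cylindrical over $\{|y|\ge2/5\}$. It therefore extends by the cylinder over the rest of $T$ to an embedded Lagrangian cobordism. The function $s$ has exactly one critical point on it, at $y=\eta=0$, and this point is nondegenerate of index two.

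Choose $\chi$ to vanish until the ball filling $T$ has become cylindrical, and concatenate. We obtain a Lagrangian $L$ which is a three-ball with a two-handle attached, i.e.~$S^2\times[0,1]$. It is exact since it is simply connected.

The positive end of $L$ is obtained from $T$ by replacing $\Lambda(f_-)$ with $\Lambda(f_+)$, and it consists of two spheres. Let $A$ be the one containing the beginning of the profile, and let $B$ be the other. By \eqref{eq:radial} and $f_+'>0$, the sheet $\eta<0$ of $\Lambda(f_+)$ belongs to $A$ and the sheet $\eta>0$ belongs to $B$. This gives the following properties.
\begin{enumerate}
\item[(i)] Where $a>0$, we have $0\le r<\pi$ along $A$ and $\pi<r\le2\pi$ along $B$.
\item[(ii)] Each of $A$ and $B$ has exactly one point over the south pole, and the point of $A$ has the \emph{smaller} $w$-coordinate.
\end{enumerate}

\subsection{Proof of Proposition \ref{prop:cylinder}}

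It remains to show that $A$ is loose in the complement of $B$. In the $(r,a)$-plane, shrink the loop of the profile of $A$ towards its double point $(1,2)$. Lift this regular homotopy by \eqref{eq:profile}, keeping the part of $A$ before the loop fixed. The two strands over the double point differ in $w$ by the area enclosed by the loop, so $A$ stays embedded. The part of $A$ after the loop is translated in the negative $w$-direction, by the amount of area lost.

By (i), the projections of $A$ and $B$ to $T^*S^2$ can meet only over the poles during this isotopy. Over the north pole nothing moves. Over the south pole $A$ moves away from $B$, by (ii). The isotopy thus takes place in the complement of $B$.

Over the complement of the poles, the colatitude $r\in(0,\pi)$ and the longitude identify $J^1S^2$ with $J^1(0,\pi)\times T^*S^1$. Here $A$ is the product of its profile with the zero section, and $a$ is the momentum dual to $r$. Along $B$ this momentum is negative. Consider the region where $(r,a)$ lies in $[1/2,3/2]\times[3/2,5/2]$. It is disjoint from $B$, and at the end of the isotopy the profile of $A$ meets it in a single arc with an arbitrarily small loop. Lemma \ref{lem:loose} shows that $A$ is loose in $Y\setminus B$.
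\qed

\section{From Lagrangian cylinders to plastikstufes}
\label{sec:ps}

\subsection{A loop of contactomorphisms}

A smooth loop $g_\varphi$, $\varphi\in\R/2\pi\Z$, of contactomorphisms of $(M,\ker\alpha)$ defines a map $G(y,\varphi)=g_\varphi(y)$. We write
\begin{equation}
\label{eq:ham}
G^*\alpha=c\,(\alpha+h\,d\varphi),\qquad c>0,
\end{equation}
so that $h=\alpha\bigl((dg_\varphi)^{-1}\partial_\varphi g_\varphi\bigr)$.

The next lemma is a version of Liu's theorem \cite{Liu} that loose Legendrians admit contractible positive loops. We include a proof. The idea of using a loop which is positive along a non-Legendrian submanifold is due to Dimitroglou Rizell--Sullivan \cite{DRS}.

\begin{lem}
\label{lem:loop}
Let $A$ be a closed connected loose Legendrian in a possibly open contact manifold $(M^{2n+1},\ker\alpha)$, $n\ge2$. There is a compactly supported loop of contactomorphisms for which $h<0$ on $A\times S^1$.
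\end{lem}

\begin{proof}
Put $\xi=\ker\alpha$. The Legendrian planes have codimension $n(n+1)/2>n$ among all tangent $n$-planes. Hence a generic smooth perturbation $Z$ of $A$ has no Legendrian tangent plane.

For a function $H$ let $X_H$ be the contact vector field with $\alpha(X_H)=H$, so that $d\alpha(X_H,\cdot)=-dH$ on $\xi$. As $H$ ranges over the functions vanishing on $Z$, the value of $X_H$ at a point $y\in Z$ ranges over the symplectic complement of $T_yZ\cap\xi$ in $\xi$. This complement is not isotropic, since $T_yZ$ is not Legendrian. Along $Z$ we also have $X_{\chi H}=\chi X_H$ for any cut-off function $\chi$. We can therefore find finitely many compactly supported functions $H_j,K_j$, $j=1,2,\ldots$, vanishing on $Z$, such that the functions $d\alpha(X_{H_j},X_{K_j})$ are non-negative on $Z$ and have no common zero there. Put
$$V_\varphi=\sum_j\left(\cos(j\varphi)X_{H_j}+\sin(j\varphi)X_{K_j}\right),\qquad k_\varphi=\alpha([V_\varphi,\dot V_\varphi]),$$
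where the dot denotes $\partial_\varphi$. Along $Z$ we have $\alpha(\dot V_\varphi)=0$ and $k_\varphi=d\alpha(V_\varphi,\dot V_\varphi)$. The mean $\bar k$ of $k_\varphi$ over $\varphi$ thus equals $\sum_jj\,d\alpha(X_{H_j},X_{K_j})>0$ on $Z$.

Since $\bar k-k_\varphi$ has mean zero, there is a loop $W_\varphi$ of compactly supported contact vector fields with $\alpha(\dot W_\varphi)=\frac12(\bar k-k_\varphi)$. Let $g_\varphi$ be the time-one flow of $\epsilon V_\varphi+\epsilon^2W_\varphi$. Then
$$(dg_\varphi)^{-1}\partial_\varphi g_\varphi=\epsilon\dot V_\varphi+\epsilon^2\left(\dot W_\varphi+\tfrac12[V_\varphi,\dot V_\varphi]\right)+O(\epsilon^3),$$
and so $h=\frac12\epsilon^2\bar k+O(\epsilon^3)$ on $Z\times S^1$. Fix a small $\epsilon>0$ and reverse the direction of the loop. Then $h<0$ on $\mathcal O\times S^1$ for some open neighbourhood $\mathcal O$ of $Z$.

The smooth isotopy from $A$ to $Z$ makes $Z$ a formal Legendrian. By Theorem \ref{thm:murphy}, applied first in $\mathcal O$ and then in $M$, the Legendrian $A$ is isotopic to one contained in $\mathcal O$. Choose a compactly supported contactomorphism $\psi$ with $\psi(A)\subset\mathcal O$. The loop $\psi^{-1}g_\varphi\psi$ has the required property.
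\end{proof}

\subsection{A neighbourhood lemma}

The following is a standard application of Moser's method.

\begin{lem}
\label{lem:nbhd}
Let $\iota_j\colon P^{n+1}\to(M_j^{2n+1},\ker\alpha_j)$, $j=0,1$, be embeddings. Suppose that $\beta=\iota_0^*\alpha_0$ has compact zero set and satisfies $\beta\wedge d\beta=0$, and that $\iota_1^*\alpha_1$ is a positive multiple of $\beta$. If $\iota_1\iota_0^{-1}$ extends to a coorientation preserving contactomorphism $\psi$ near the zero set of $\beta$, then it extends to a contactomorphism near any compact subset of $P$.
\end{lem}

\begin{proof}
Rescale $\alpha_1$ so that $\iota_1^*\alpha_1=\beta$ and, near the zero set, $\psi^*\alpha_1=\alpha_0$. Where $\beta\ne0$, the kernel $F$ of $\beta$ is a Lagrangian subbundle of $\xi_j=\ker\alpha_j$. Choose Lagrangian complements $F_j\subset\xi_j$ which correspond under $d\psi$ near the zero set. Then $TM_j=TP\oplus F_j$ along $\{\beta\ne0\}$, and $d\alpha_j$ identifies $F_j$ with $F^*$.

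The resulting isomorphism $TM_0|_P\to TM_1|_P$ agrees with $d\psi$ near the zero set, so it extends over all of $P$. It is the identity on $TP$, and it matches the forms $\alpha_j$ as well as the forms $d\alpha_j|_{\xi_j}$. Realise it as the differential of a diffeomorphism between tubular neighbourhoods. Under this identification, $(1-t)\alpha_0+t\alpha_1$ is a contact form near $P$ for all $t\in[0,1]$. The vector field from Gray's theorem vanishes along $P$, because $\alpha_1-\alpha_0$ does. Its flow gives the extension.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}

The plastikstufe will be the product of the Lagrangian cylinder with a circle. Products of this kind are used in \cite{MNW} to produce Legendrian open books. The end over $B$ closes up to the core, and the loop of contactomorphisms makes room for the end over $A$ to become the boundary.

The contact structure on $M\times\C$ does not depend on the choice of $\alpha$, up to rescaling $u$. We may thus assume that $\alpha$ is the standard form $\lambda+dw$ of $J^1S$ near both $A$ and $B$.

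\emph{Making room.} Apply Lemma \ref{lem:loop} to $A\subset M\setminus B$, and extend the loop by the identity. We use it to change the trivialisation, as in \cite{EKP}. With $c$ and $h$ as in \eqref{eq:ham}, put
\begin{gather*}
\mathcal D=\{(y,\varphi,u)\in M\times S^1\times\R;\ u>h(y,\varphi)\},\\
\Psi(y,\varphi,u)=\bigl(g_\varphi(y),\ \varphi,\ c(y,\varphi)\,(u-h(y,\varphi))\bigr).
\end{gather*}
Then $\Psi$ is a diffeomorphism from $\mathcal D$ to $M\times(\C\setminus\{0\})$, and
$$\Psi^*(\alpha+u\,d\varphi)=c\,(\alpha+u\,d\varphi).$$
For $y$ near $B$ we have $h=0$, and $\Psi$ is the identity. For $y$ near $A$ the domain $\mathcal D$ contains all points with $|u|$ small.

\emph{The embedding.} Let $L$ be the filling. After multiplying the coordinate $s$ by a small constant, we may assume that $L$ is cylindrical in $\{s\ge s_0\}$, where $1/s_0>\max h$. Since $h\le0$ over $A\sqcup B$, we then have
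\begin{equation}
\label{eq:room}
1/s>h(y,\varphi)\quad\text{for all }(s,y)\in L\text{ and all }\varphi.
\end{equation}
Parametrise $L$ by $(q,\rho)\in S\times(0,\pi)$, writing its points as $(1/u(q,\rho),\,y(q,\rho))$. Choose this parametrisation so that, near $\rho=0$ and near $\rho=\pi$, the point $y$ is independent of $\rho$ and runs through $B$ and $A$, respectively, while
\begin{equation}
\label{eq:u}
u=\frac{\rho\sin\rho}{|\cos\rho|}.
\end{equation}
By exactness, $y^*\alpha=u\,dF$ for a function $F$ on $S\times(0,\pi)$, which is constant near each end. Extend $y$, $u$ and $F$ by the same formulas to $\rho<\pi+\delta$, where $\delta>0$ is small. By \eqref{eq:room}, and since $h<0$ over $A$, the map
$$(\rho,\varphi,q)\longmapsto\bigl(y(q,\rho),\ \varphi-F(q,\rho),\ u(q,\rho)\bigr)$$
takes values in $\mathcal D$. It is an embedding, since it parametrises $L\times S^1$ where $u>0$ and $A\times S^1\times\{u\}$ for each small $u\le0$. It pulls $\alpha+u\,d\varphi$ back to $u\,d\varphi$.

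Compose this map with $\Psi$. Near $\rho=0$ the composition parametrises the product of $B$ with a punctured disc in $\C$, and by \eqref{eq:u} it extends smoothly over $\rho=0$. We obtain an embedding
$$\iota_1\colon P=\{z=0,\ \rho<\pi+\delta\}\times S\longrightarrow M\times\C$$
which pulls the contact form back to a positive multiple of $\beta=\rho\sin\rho\,d\varphi$. The inclusion $\iota_0$ of $P$ into $(\R^3\times T^*S,\alpha_{\mathrm{ot}}+\lambda)$ pulls the contact form back to $\beta$.

\emph{The germ.} The zero set of $\beta$ is $\{\rho=0\}\cup\{\rho=\pi\}$. Near each of these two components, consider the map from $\R^3\times T^*S$ given by
$$(\rho,\varphi,z,q,p)\longmapsto\left(\left(q,\frac{p}{|\cos\rho|},\,w=\frac{z\cos\rho}{|\cos\rho|}\right),\ \varphi-F,\ u=\frac{\rho\sin\rho}{|\cos\rho|}\right).$$
Here the first entry lies in the neighbourhood $J^1S$ of $B$ or of $A$, and $F$ is constant. This map is a local diffeomorphism which pulls $\lambda+dw+u\,d\varphi$ back to $(\alpha_{\mathrm{ot}}+\lambda)/|\cos\rho|$. Followed by $\Psi$, which near $B$ is the identity of $M\times\C$, it extends $\iota_1\iota_0^{-1}$ near the zero set. Lemma \ref{lem:nbhd} now provides a contact embedding of a neighbourhood of $D_{\mathrm{ot}}\times0_S$.
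\qed

\section{Closed examples}
\label{sec:closed}

\subsection{Products with surfaces}

Branched covers of Bourgeois' contact manifolds were used by Presas \cite{Pr} to construct plastikstufes, and their weak fillings were studied by Gironella \cite{Gi}; see also \cite{MNW}. We give a direct proof of the version that we need.

\begin{prop}
\label{prop:closing}
Let $(M^{2n+1},\ker\alpha)$ be a closed contact manifold with a weak filling $(X,\omega)$, and let $K$ be a compact subset of $(M\times T^*S^1,\ker(\alpha+p\,d\varphi))$. There is a closed surface $\Sigma$ of positive genus and a contact structure on $M\times\Sigma$ which admits a contact embedding of a neighbourhood of $K$, and which is weakly filled by $(X\times\Sigma,\omega+\nu)$ for some area form $\nu$.
\end{prop}

\begin{proof}
Rescaling $p$ shows that the statement does not depend on the choice of $\alpha$. By Bourgeois' theorem \cite{Bo} we may choose $\alpha$ and functions $f_1,f_2$ on $M$ so that $\alpha+\vartheta$, with $\vartheta=f_1\,dt_1+f_2\,dt_2$, is a positive contact form on $M\times\T^2$.

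\emph{The contact structure.} Fix an embedded arc $I\subset\T^2$. Let $\Pi\colon\Sigma_0\to\T^2$ be a double cover branched at the endpoints of $I$, whose restriction over $\T^2\setminus I$ is connected. Then $\Gamma=\Pi^{-1}(I)$ is a non-separating circle. Near each branch point we take a coordinate $\zeta$ in which $\Pi(\zeta)=\zeta^2$ and in which $\Gamma$ is the real axis. Let $\beta$ be a one-form on $\Sigma_0$ obtained by cutting off $|\zeta|^2d(\arg\zeta)$ in these two charts. It vanishes on $T\Gamma$. Put
$$\widetilde\alpha=\alpha+\Pi^*\vartheta+\epsilon\beta.$$
For $\epsilon=0$ the form $\widetilde\alpha\wedge d\widetilde\alpha^{n+1}$ is non-negative, and it vanishes only over the branch points. There its derivative in $\epsilon$ is $(n+1)\,\alpha\wedge d\alpha^n\wedge d\beta>0$. Hence $\widetilde\alpha$ is a contact form for small $\epsilon>0$.

\emph{A neighbourhood of $M\times\Gamma$.} Over a path in the base, each of the above forms restricts to $\alpha+H_t\,dt$ for some functions $H_t$ on $M$. The flow of the contact Hamiltonian $-H_t$, which we call parallel transport, turns this restriction into a positive multiple of $\alpha$. Trivialise $M\times I$ in this way, pull the trivialisation back to $M\times\Gamma$, and extend it by parallel transport for $\widetilde\alpha$ along short segments normal to $\Gamma$. Let $\varphi$ be the coordinate along $\Gamma$ and $t$ the normal coordinate. Then $\widetilde\alpha$ becomes a positive multiple of $\alpha+H\,d\varphi$, where $H=0$ for $t=0$. The contact condition says that $\partial_tH\ne0$. Using $p=H$ as a coordinate, we obtain a contact embedding of $M\times S^1\times(-\delta,\delta)\subset M\times T^*S^1$ for some $\delta>0$.

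Since $\Gamma$ is non-separating, for every $d$ there is an unbranched cyclic cover $\Sigma\to\Sigma_0$ of degree $d$ in which the preimage of $\Gamma$ is connected. With the pulled back contact form, still denoted by $\widetilde\alpha$, the manifold $M\times\Sigma$ contains
$$M\times(\R/2\pi d\Z)\times(-\delta,\delta)\cong M\times S^1\times(-d\delta,d\delta).$$
For large $d$ this contains $K$.

\emph{The filling.} For an area form $\nu$ on $\Sigma$ we have
$$\widetilde\alpha\wedge(\omega+\nu+t\,d\widetilde\alpha)^{n+1}=\widetilde\alpha\wedge(\omega+t\,d\widetilde\alpha)^{n+1}+(n+1)\,\alpha\wedge(\omega+t\,d\alpha)^n\wedge\nu.$$
The second term is positive for all $t\ge0$. Since $\widetilde\alpha$ is a contact form, the first term is positive for all $t$ beyond some $t_0$. After multiplying $\nu$ by a large constant, the sum is positive for $0\le t\le t_0$ as well.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

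By Proposition \ref{prop:cylinder} and Theorem \ref{thm:criterion}, there is a plastikstufe with core $S^2$ in $Y\times\C$. It lies in $Y\times D$ for some bounded open disc $D$. Choose a symplectic embedding $j\colon D\to T^*S^1$, and write $j^*(p\,d\varphi)=u\,d\varphi+dF$. If $\phi^t$ denotes the Reeb flow of $\alpha$, then
$$(y,\zeta)\mapsto\bigl(\phi^{-F(\zeta)}(y),\,j(\zeta)\bigr)$$
is a contact embedding of $Y\times D$ into $Y\times T^*S^1$. Propositions \ref{prop:filling} and \ref{prop:closing} now give a weakly fillable contact structure on a closed seven-manifold $Y\times\Sigma_1$ which contains a plastikstufe with core $S^2$.

If a contact manifold $M$ contains a plastikstufe with core $S$, then its product with the zero section is a plastikstufe with core $S\times S^1$ in $M\times T^*S^1$. Repeated use of Proposition \ref{prop:closing} thus gives, for every $n\ge3$, a contact structure on
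$$Y\times\Sigma_1\times\cdots\times\Sigma_{n-2}$$
which contains a plastikstufe with core $S^2\times\T^{n-3}$. It is weakly filled by the symplectic product $X_\epsilon\times\Sigma_1\times\cdots\times\Sigma_{n-2}$. Since $c_1(X_\epsilon)=0$ and the surfaces are aspherical, the first Chern class of this filling vanishes on $\pi_2$. The filling is therefore semipositive, and the contact structure is tight by the consequence of Theorem \ref{thm:mnw} noted above.
\qed

\section{Further directions}

By Theorem \ref{thm:mnw}, the symplectic forms of our fillings are not exact on the plastikstufes. This is essential to the proof of tightness, and the following two questions are not settled by it.

\begin{question}
Does every plastikstufe which is contained in a ball, with arbitrary core, force overtwistedness?
\end{question}

\begin{question}
For which closed manifolds $S$ does $D_{\mathrm{ot}}\times0_S\subset\R^3\times T^*S$ have a tight neighbourhood?
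\end{question}

By Theorems \ref{thm:known} and \ref{thm:main}, there is no such neighbourhood for $S=\T^k$, while there is one for $S=S^2\times\T^k$. For the spheres $S^m$ with $m\ge3$ every closed two-form on the core is exact, so a proof of tightness would need a tool other than weak fillings.

\end{document}
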